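\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathbb W}
\newcommand{\BB}{\mathbb B}
\newcommand{\GG}{\mathbb G}
\newcommand{\LL}{\mathbb L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\sM}{\mathsf M}
\newcommand{\sP}{\mathsf P}
\newcommand{\sK}{\mathsf K}
\newcommand{\sN}{\mathsf N}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fH}{\mathfrak H}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\osc}{osc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
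\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title[The KPZ fixed point on an interval]{On the convergence of the open KPZ equation to the KPZ fixed point on an interval}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Open KPZ equation; KPZ fixed point; Markov semigroup; commuting kernels; Matsumoto--Yor theorem}
\subjclass[2020]{60H15, 60J25, 60K35}

\begin{document}

\begin{abstract}
We prove that the KPZ equation on $[0,L]$ with Neumann parameters $u/\sqrt L$ and $v/\sqrt L$ converges under the 1:2:3 scaling, for all real $u,v$ and all continuous initial profiles, as predicted by Barraquand and Le Doussal. This constructs the KPZ fixed point on an interval. Its postulated stationary measures, known through dual representations of Laplace transforms, are indeed stationary, and the same process is the limit of a Brownian last passage model. The proof uses no formula for transition probabilities and no convergence theorem on the line or half-line. It rests on a commuting family of Markov kernels that interpolates between the two models.
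\end{abstract}
\maketitle

\section{Introduction}

Much of what is known about random growth on an interval concerns the steady state, and was found through identities between Laplace transforms. Here is the example relevant to us. Let $B_1,B_2$ be independent standard Brownian motions on $[0,1]$ and put $X=B_1-B_2$. For $u,v\in\R$ let $\PP_{u,v}$ be the probability measure with density proportional to
\begin{equation}\label{eq:stat}
\exp\Big((u+v)\min_{[0,1]}X-vX(1)\Big),
\end{equation}
and let $Y$ be the radial part of the isotropic Cauchy process in $\R^3$. If $u,v>0$, $0=x_0<\dots<x_d=1$ and $u>c_1>\dots>c_d>-v$, then
\begin{equation}\label{eq:dual}
\E_{u,v}\Big[e^{-\sum_j c_j(X(x_j)-X(x_{j-1}))}\Big]
=C_{u,v}\int_0^\infty\E\bigg[\frac{e^{-\sum_j(x_j-x_{j-1})Y^2_{c_1-c_j}}}{(v+c_d)^2+Y^2_{c_1-c_d}}\,\bigg|\,Y_0=y\bigg]\frac{y^2\,\dd y}{(u-c_1)^2+y^2}.
\end{equation}
Such identities go back to \cite{BW,BWW}, and \eqref{eq:dual} is an instance of the general theory of Kuznetsov and Wang \cite{KW}. The law $\Pi_{u,v}$ of $B_1$ under $\PP_{u,v}$ is the scaling limit of the stationary measures of the open KPZ equation and of open ASEP \cite{BLD22,BK,BWW}; see also \cite{CK,BKWW}. It is called the stationary measure of the \emph{KPZ fixed point on an interval}. The name was given in anticipation, since in all these papers the Markov process in question is conjectural.

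The conjecture has a precise form. Let $\xi$ be space-time white noise, write $L=\beta^2$, and let $Z$ be the mild solution on $[0,L]$ of
\begin{equation}\label{eq:SHE}
\partial_tZ=\tfrac12\partial_x^2Z+Z\xi,\qquad
\partial_xZ|_{x=0}=\big(\tfrac u\beta-\tfrac12\big)Z,\qquad
\partial_xZ|_{x=L}=-\big(\tfrac v\beta-\tfrac12\big)Z.
\end{equation}
For positive continuous initial data it exists, is unique and is positive \cite{CS,Par}. By definition $\log Z$ solves the open KPZ equation with parameters $u/\beta$ and $v/\beta$. Barraquand and Le Doussal \cite[Section 1.3]{BLD25} predict that
\begin{equation}\label{eq:H}
H^L_t(x)=L^{-1/2}\Big(\log Z(L^{3/2}t,Lx)+\tfrac1{24}L^{3/2}t\Big),\qquad x\in[0,1],
\end{equation}
has a limit as $L\to\infty$. This leads to three questions.
\begin{itemize}
\item[(i)] Does $H^L$ converge to a Markov process, and is $\Pi_{u,v}$ stationary for it?
\item[(ii)] Is the limit shared by other models?
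\item[(iii)] What can take the place of an exact formula for the law at a finite time?
\end{itemize}

Our main result, Theorem \ref{thm:main}, answers the first question affirmatively for all $u,v\in\R$ and all continuous initial profiles. On the second, it shows that a family of Brownian polymers in a strip, including a last passage model, has the same limit. It also gives an exact duality between the limits with parameters $(u,v)$ and $(-u,-v)$.

On the line, the KPZ fixed point was constructed in \cite{MQR}; for convergence of the KPZ equation see \cite{QS,Vir,Wu}. The half-line limit was obtained from Pfaffian models in \cite{Zha,DZ}, and the periodic limit in \cite{BLL,ACS}. The closest work is that of Aggarwal, Corwin and Schmid \cite{ACS}, who glue full-space limits to treat periodic models. They note that no such scaling limit is available on an interval, and suggest that gluing half-space limits should work for open TASEP. We use none of these results.

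Our answer to the third question is commutativity. Two commuting contraction semigroups are close as soon as their generators are close on a family of initial laws, and this family need not be preserved by the dynamics. Section \ref{sec:frame} turns this into a convergence criterion. Section \ref{sec:family} constructs a commuting family of kernels with two boundaries, and Section \ref{sec:step} computes one step from a Brownian initial profile. Section \ref{sec:KPZ} shows that the open KPZ equation lies in the closure of the family.

Several ideas are borrowed. The inequality for commuting generators comes from Yosida's proof of the Hille--Yosida theorem \cite[Lemma 1.2.5]{EK}. Growth models were compared through their generators, by different means, in \cite{QS}. Our kernels are built from the Brownian queue of O'Connell and Yor \cite{OY} and a theorem of Matsumoto and Yor \cite{MY}. They are modelled on double-row transfer matrices and Baxter operators for open chains \cite{Skl,LP}. The map that exchanges two of them is an analogue of the periodic Pitman transform \cite{CGS}, and the boundary weights are those of the log-gamma polymer on a strip \cite{BCY}.

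The convergence we prove is uniform in space and joint over finitely many times. We do not prove tightness in time or uniqueness of the stationary law of the limit, and we do not treat infinite $u,v$ or exclusion processes.

\section{Limits of commuting Markov kernels: a framework}\label{sec:frame}

Let $\cC=C[0,1]$ with the supremum norm, and write $\ip\varphi h=\int_0^1\varphi h$. For $F:\cC\to\mathbb C$, let $\|F\|_{\rm BL}$ be the larger of $\sup|F|$ and the Lipschitz constant of $F$. A Markov kernel on $\cC$ is \emph{admissible} if it commutes with the shifts $h\mapsto h+c$, $c\in\R$, and does not increase the Lipschitz constant of bounded functions. An example is the law of $\cT h$, where $\cT$ is a random order-preserving map that commutes with shifts.

We write $Q_j\to Q$ if $Q_j(h,\cdot)\to Q(h,\cdot)$ weakly for every $h$. If the $Q_j$ are admissible, then so is $Q$, and $Q_j(h_j,\cdot)\to Q(h,\cdot)$ whenever $h_j\to h$. Consequently products of such kernels converge, as do the finite-dimensional distributions that they define.

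Fix $u,v\in\R$. Let $\W_0$ be the law of a standard Brownian motion $B$ on $[0,1]$, let $\W$ be the law of $c+B$ with $c$ distributed according to Lebesgue measure, and put
\[
\W_{u,v}(\dd h)=e^{-uh(0)-vh(1)}\,\W(\dd h).
\]
For a real $\eta\in C^1[0,1]$, let $\fA_\eta$ be the space of bounded Lipschitz functions with $F(h+c)=e^{-\ii c\int\eta}F(h)$. Admissible kernels are contractions on $\fA_\eta$. For $F\in\fA_\eta$ define
\begin{equation}\label{eq:mu}
\mu_\eta(F)=\int F(h)\,e^{\ip{u+v+\ii\eta}h-uh(0)-vh(1)}\,\W_0(\dd h).
\end{equation}
The integrand is invariant under shifts. Throughout, $a,\beta\to\infty$ means $\min(a,\beta)\to\infty$.

\begin{assumption}\label{as}
For $a,\beta\ge a_0$ we are given admissible kernels $Q_{a,\beta}$ and time steps $\tau=\tau_{a,\beta}>0$, with $\tau\to0$ as $a,\beta\to\infty$, such that:
\begin{itemize}
\item[(i)] $Q_{a,\beta}Q_{a',\beta}=Q_{a',\beta}Q_{a,\beta}$;
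\item[(ii)] $\W_{u,v}Q_{a,\beta}\le e^{C\tau}\W_{u,v}$ for a constant $C$;
\item[(iii)] for each $\eta$, the quantity $\tau^{-1}\mu_{\theta\eta}(Q_{a,\beta}F-F)$ converges to a bounded limit as $a,\beta\to\infty$, uniformly over $\theta\in[-1,1]$ and $F\in\fA_{\theta\eta}$ with $\|F\|_{\rm BL}\le1$;
\item[(iv)] for each $a$, we have $Q_{a,\beta}\to Q_{a,\infty}$ and $\tau_{a,\beta}\to\tau_{a,\infty}\in(0,\infty)$ as $\beta\to\infty$.
\end{itemize}
\end{assumption}

Condition (ii) is used only for tightness. By a \emph{ball law} we mean the normalized restriction of $\W_{u,v}$ to an open ball of $\cC$.

\begin{lemma}\label{lem:tight}
Let $Q_j$ be admissible kernels with $\W_{u,v}Q_j\le C\W_{u,v}$. Let $\mathsf m:\cC\to\R$ be continuous, with $\mathsf m(h+c)=\mathsf m(h)+c$ and $|\mathsf m(h)|\le\|h\|_\infty$.
\begin{itemize}
\item[(i)] If $\nu$ is a ball law and $\mathsf m$ is tight under $\nu Q_j$, then the laws $\nu Q_j$ are tight.
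\item[(ii)] If $\nu Q_j$ converges weakly for every ball law $\nu$, then $Q_j$ converges.
\end{itemize}
\end{lemma}
\begin{proof}
Since $\|B\|_\infty$ has all exponential moments, the restriction of $\W_{u,v}$ to $\{|\mathsf m|\le R\}$ is finite, hence tight. This gives (i). If the ball has centre $h$ and radius $\epsilon$, then $|\nu Q_jF-Q_jF(h)|\le\epsilon\|F\|_{\rm BL}$. Thus in (ii) the sequence $Q_j(h,\cdot)$ is Cauchy in the bounded Lipschitz metric, which is complete.
\end{proof}

\begin{theorem}\label{thm:frame}
Under Assumption \ref{as} there is a semigroup $(P_t)_{t\ge0}$ of admissible kernels, continuous in $t$ and with $P_0$ the identity, such that $Q_{a,\beta}^l\to P_t$ whenever $a,\beta\to\infty$ and $l\tau_{a,\beta}\to t$.
\end{theorem}
\begin{proof}
Put $A_{a,\beta}=\tau^{-1}(Q_{a,\beta}-1)$ and $S^{a,\beta}_t=\exp(tA_{a,\beta})$. The latter is a Poisson mixture of powers of $Q_{a,\beta}$, so it is admissible. By (i),
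\[
S_t^{a',\beta}-S_t^{a,\beta}=\int_0^t(A_{a',\beta}-A_{a,\beta})\,S_s^{a',\beta}S_{t-s}^{a,\beta}\,\dd s.
\]
Hence (iii) gives, for $F\in\fA_\eta$ and $a',\beta\ge a$,
\begin{equation}\label{eq:key}
\big|\mu_\eta(S_t^{a',\beta}F)-\mu_\eta(S_t^{a,\beta}F)\big|\le t\,\varepsilon_\eta(a)\|F\|_{\rm BL},\qquad \lim_{a\to\infty}\varepsilon_\eta(a)=0.
\end{equation}
By (iv), $\mu_\eta(S_t^{a,\beta}F)$ converges as $\beta\to\infty$ with $a$ fixed. Therefore $\mu_\eta(S_t^{a',\beta}F)$ is Cauchy as $a',\beta\to\infty$. Dropping the indices, (iii) also gives $|\mu_\eta(Q^lF-Q^{l'}F)|\le C\tau|l-l'|$, and so
\[
|\mu_\eta(Q^lF-S_tF)|\le C\big(|l\tau-t|+\sqrt{t\tau}\big).
\]
Thus $\mu_\eta(Q^lF)$ converges, to a limit that depends only on $t,\eta$ and $F$.

The functions $Q^lF$ are uniformly bounded and uniformly Lipschitz, so every subsequence has a pointwise convergent subsequence. Let $F'$ be the difference of two such limits. Then $\mu_{\eta+\eta'}(F')=0$ for all $\eta'\in C^1$ with $\int\eta'=0$. The functionals $\ip{\eta'}{\cdot}$ form a linear space that generates the Borel sets of $\{h:h(0)=0\}$. By uniqueness of Fourier transforms $F'=0$ $\W_0$-almost everywhere, and hence everywhere. So $Q^lF$ converges pointwise. This applies to every $F(h)=\exp(\ii\sum_j\theta_jh(x_j))$.

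By Lemma \ref{lem:tight} it remains to prove that $\ip1h$ is tight under $\nu Q^l$ for each ball law $\nu$. Let $(h_l)$ be the chain started from the probability measure $\mu_0/\mu_0(1)$. The characteristic function of $\ip1{h_l-h_0}$ is
\[
\theta\mapsto\mu_{-\theta}(Q^lF_\theta)/\mu_0(1),\qquad F_\theta(h)=e^{\ii\theta\ip1h}.
\]
It converges for each $\theta$. The bound \eqref{eq:key} is uniform in $|\theta|\le1$, so on $[-1,1]$ the limit is a uniform limit of the continuous functions $\mu_{-\theta}(S_t^{a,\infty}F_\theta)/\mu_0(1)$. By L\'evy's theorem $\ip1{h_l-h_0}$ is tight. Under $\nu$ the law of $h_0-h_0(0)$ is dominated by a multiple of $\mu_0$, and $\ip1{h_0}$ is bounded. This gives the required tightness.

The semigroup property follows from $Q^{l+l'}=Q^lQ^{l'}$. Continuity in $t$ follows by a diagonal argument, because the convergence holds whenever $l\tau\to t$.
\end{proof}

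\section{A commuting family of random kernels}\label{sec:family}

\subsection{Definition}
In this section paths are positive continuous functions on $[0,L]$. Let $\BB$ be the law of $e^B$, where $B$ is a standard Brownian motion. Let $\LL$ be the law of $e^{c+B}$ with $c$ Lebesgue distributed, and let $\GG(\dd\gamma)=\gamma^{-1}e^{-\gamma}\dd\gamma$ on $(0,\infty)$.

For two paths $p_1,p_2$ starting from $1$, put
\[
J(x)=\int_0^xp_1p_2,\qquad s=\frac1{J(L)},\qquad\Lambda=s^2p_1(L)p_2(L),\qquad T_z(p_1,p_2)=\frac{(p_1,p_2)}{1+zJ}\quad(z>-s).
\]
The maps $T_z$ form a flow. It sends $J$ to $J/(1+zJ)$ and $s$ to $s+z$, and it fixes $\Lambda$. An orbit is determined by the paths $p_1/p_2$ and $J/\sqrt{p_1p_2}$, and is parametrized by $s\in(0,\infty)$. The theorem of Matsumoto and Yor \cite[Theorem 1.6 and Proposition 1.7]{MY} states that under $\BB^2$ the conditional law of $s$ given the orbit is proportional to
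\begin{equation}\label{eq:MY}
s^{-1}e^{-s-\Lambda/s}\,\dd s.
\end{equation}

Given paths $f,g$ starting from $1$ and a number $\gamma_0>0$, define
\begin{equation}\label{eq:G}
G(x,y)=f(x)g(y)I(x\wedge y),\qquad I(x)=\frac1{\gamma_0}+\int_0^x\frac1{fg}.
\end{equation}
We write
\[
\gamma(x)=\frac1{G(x,x)}=\frac{I'(x)}{I(x)},\qquad i(x)=\gamma_0I(x)=\exp\int_0^x\gamma,\qquad m=i(L).
\]
With $\tilde f=fi$ and $\tilde g=gi$, the kernel also has the backward form
\begin{equation}\label{eq:Gback}
G(x,y)=\tilde f(x)\tilde g(y)K(x\vee y),\qquad K(x)=\frac1{\gamma_0i(x)}=\frac1{\gamma(L)\tilde f(L)\tilde g(L)}+\int_x^L\frac1{\tilde f\tilde g}.
\end{equation}
Let $\sM$ be the $\sigma$-finite law of $G$ when $(f,g,\gamma_0)$ has law $\BB^2\otimes\GG$. It is invariant under transposition. The next lemma is a form of the Burke property of \cite{OY}.

\begin{lemma}\label{lem:Burke}
Under $\sM$, the triple $(\tilde f,\tilde g,\gamma(L))$ has law $\BB^2\otimes\GG$. In particular $\sM$ is invariant under the reflection $G\mapsto G(L-\cdot,L-\cdot)$.
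\end{lemma}
\begin{proof}
We have $(1/\tilde f,1/\tilde g)=T_{\gamma_0}(1/f,1/g)$. Let $s_+$ and $s_-=s_++\gamma_0$ be the parameters of $(1/f,1/g)$ and $(1/\tilde f,1/\tilde g)$ on their common orbit. Then $m=s_-/s_+$ and $\gamma(L)=\Lambda/s_+-\Lambda/s_-$. By \eqref{eq:MY}, on a fixed orbit $\sM$ equals
\begin{equation}\label{eq:Morbit}
e^{-s_--\Lambda/s_+}\frac{\dd s_+\,\dd s_-}{s_+(s_--s_+)}
\end{equation}
up to the normalization of \eqref{eq:MY}. In the variables $(s_-,\gamma(L))$ this is the product of \eqref{eq:MY} and $\GG$.
\end{proof}

Now let $L=\beta^2$ and $\alpha=a/\beta$. Define the probability measure
\begin{equation}\label{eq:law}
\sM^{u,v}_{a,\beta}\ \propto\ \gamma(0)^{u/\beta}\,\gamma(L)^{v/\beta}\,m^\alpha\Big(1-\frac1m\Big)^{-(u+v)/2\beta}\mathbf 1_{\{\log m\ge a\beta/20\}}\ \sM .
\end{equation}
The indicator makes the mass finite when $a,\beta\ge a_0(u,v)$; see Lemma \ref{lem:dec}. Reflection interchanges $u$ and $v$. Let $\psi$ be the digamma function. For $G$ with law \eqref{eq:law}, put
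\begin{equation}\label{eq:T}
\cT h(x)=\frac1\beta\log\Big(e^{2\psi(\alpha)}\int_0^LG(Lx,y)e^{\beta h(y/L)}\,\dd y\Big),\qquad \tau_{a,\beta}=-\frac{2\psi''(\alpha)}{\beta^3}.
\end{equation}
The law of $\cT h$ defines an admissible kernel $Q_{a,\beta}=Q^{u,v}_{a,\beta}$.

\subsection{Commutation}

\begin{proposition}\label{prop:comm}
Let $G_1,G_2$ be independent with laws $\sM^{u,v}_{a_1,\beta}$ and $\sM^{u,v}_{a_2,\beta}$. Then the integral operators $G_1G_2$ and $G_2G_1$ have the same law.
\end{proposition}
\begin{proof}
Each factor has the law of its transpose. It therefore suffices to show that $G_1G_2$ has the law of its transpose. The density of $(G_1,G_2)$ with respect to $\sM^2$ is a function $\Omega$ of
\[
m_1,\quad m_2,\quad r_0=\gamma_1(0)\gamma_2(0),\quad r_L=\gamma_1(L)\gamma_2(L).
\]
The map $\mathsf t:(G_1,G_2)\mapsto(G_2^{\top},G_1^{\top})$ preserves $\sM^2$ but not $\Omega$. We correct this by a change of variables that leaves the product unchanged.

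\emph{Step 1: a flow preserving the product.} Write $G_1$ in the form \eqref{eq:G}, with data $f,g,I$, and $G_2$ in the form \eqref{eq:Gback}, with data $\tilde f,\tilde g,K$. By Lemma \ref{lem:Burke}, $\sM^2$ is a product measure in the coordinates $f,g,\tilde f,\tilde g,\gamma_1(0),\gamma_2(L)$. Let $T_z$ act on the pair $(g,\tilde f)$, so that $J=\int_0^\cdot g\tilde f$, and keep the other four coordinates fixed. With the measures $\mathsf i=I(0)\delta_0+\dd I$ and $\mathsf k=K(L)\delta_L-\dd K$, we have
\[
G_1G_2(x,y)=f(x)\tilde g(y)\int_{[0,x]}\int_{[y,L]}\big(J(y')-J(x')\big)^+\,\mathsf k(\dd y')\,\mathsf i(\dd x').
\]
The flow multiplies $\mathsf i$ and $\mathsf k$ by $R=1+zJ$, and divides $J(y')-J(x')$ by $R(x')R(y')$. So it preserves $G_1G_2$.

The functions $i_1=I/I(0)$ and $i_2=K(0)/K$ increase from $1$ to $m_1$ and $m_2$ respectively. Put
\[
A_1=\int_0^L\dd J,\qquad A_2=\int_0^L\frac{i_1}{i_2}\,\dd J,\qquad B_+=\int_0^Li_1\,\dd J,\qquad B_-=\int_0^L\frac{\dd J}{i_2}.
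\]
Mark values after $T_z$ with a star. Integration by parts gives $K^*(0)=K(0)(1+zB_-)$ and
\begin{equation}\label{eq:star}
\begin{gathered}
m_1^*=m_1(1+zA_1)-zB_+,\qquad m_2^*=m_2\frac{1+zB_-}{1+zA_1},\qquad r_0^*=\frac{r_0}{1+zB_-},\\
r_L^*=r_L\frac{m_1(1+zA_1)}{m_1^*},\qquad A_1^*=\frac{A_1}{1+zA_1},\qquad A_2^*=\frac{A_2}{1+zB_-}.
\end{gathered}
\end{equation}
The last formula holds because $\int IK\,\dd J=G_1G_2(L,0)/f(L)$ is invariant.

\emph{Step 2: a symmetric choice of $z$.} The map $\mathsf t$ replaces $(g,\tilde f)$ by $(\tilde f/i_2,\,gi_1)$ and interchanges $i_1$ and $i_2$. Hence it interchanges $(m_1,A_1)$ with $(m_2,A_2)$, and it fixes $B_\pm$, $r_0$, $r_L$ and $m_1J'(L)$. Define
\[
\zeta=\frac{m_2-m_1}{m_1A_1-m_2A_2},\qquad\fm=m_1(1+\zeta A_1)=m_2(1+\zeta A_2),
\]
and let $S=T_\zeta$ on the set $\mathcal D=\{m_1A_1\ne m_2A_2,\ \fm>0\}$. By \eqref{eq:star}, the values of $m_1,m_2,r_0,r_L$ after $S$ are
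\[
\fm-\zeta B_+,\qquad\frac{m_1m_2(1+\zeta B_-)}{\fm},\qquad\frac{r_0}{1+\zeta B_-},\qquad\frac{r_L\fm}{\fm-\zeta B_+}.
\]
Since $\zeta$ and $\fm$ are invariant under $\mathsf t$, so are $\mathcal D$ and $\Omega\circ S$.

\emph{Step 3: the Jacobian.} Fix a point and parametrize its orbit by $w=1+zA_1\in(0,\infty)$, a constant multiple of $s$. By \eqref{eq:star}, $S$ acts on this orbit as
\begin{equation}\label{eq:mob}
w\mapsto m_2\,\frac{(A_1-B_-)-w(A_2-B_-)}{w(m_1A_1-B_+)-(m_2A_2-B_+)},
\end{equation}
and $\mathcal D$ is the set where the right side is finite and positive. All four differences in parentheses are positive. The map is nonconstant when
\[
\mathfrak d=(A_2-B_-)(m_2A_2-B_+)-(A_1-B_-)(m_1A_1-B_+)\ne0.
\]
This holds almost everywhere. Indeed $i_1=1+\gamma_1(0)\int_0^\cdot1/(fg)$, so with the other coordinates fixed, $\mathfrak d/\gamma_1(0)$ is a strictly increasing affine function of $\gamma_1(0)$.

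When $\mathfrak d\neq0$, the map \eqref{eq:mob} has a positive zero and a positive pole. It is negative outside the interval between them, and maps this interval bijectively onto $(0,\infty)$. Its derivative at $w=1$ is $m_2\mathfrak d/(m_1A_1-m_2A_2)^2$. Changing variables in \eqref{eq:MY} on each orbit, we obtain for all $\Phi\ge0$
\[
\int\Phi\,\dd\sM^2=\int_{\mathcal D}(\Phi\circ S)\,\mathcal J\,\dd\sM^2,\qquad
\mathcal J=\frac{m_1m_2|\mathfrak d|}{\fm\,(m_1A_1-m_2A_2)^2}\exp\Big(-\zeta+\frac{\zeta\,m_1J'(L)}{\fm}\Big).
\]
The function $\mathcal J$ is invariant under $\mathsf t$, which changes the sign of $\mathfrak d$. Take $\Phi=\Psi(G_1G_2)\Omega$ and apply $\mathsf t$ in the integral on the right. The only effect is to replace $G_1G_2$ by its transpose, which proves the claim.
\end{proof}

\subsection{Time reversal}

\begin{proposition}\label{prop:rev}
Let $\cT$ and $\hat\cT$ be the maps \eqref{eq:T} with parameters $(u,v)$ and $(-u,-v)$. There is a number $\lambda=\lambda_{a,\beta}>0$ such that for all Borel $\Psi\ge0$,
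\begin{equation}\label{eq:rev}
\int\E\,\Psi(h,\cT h)\,\W_{u,v}(\dd h)=\lambda\int\E\,\Psi\big(-\hat\cT(-h),h\big)\,\W_{u,v}(\dd h).
\end{equation}
In particular, $\W_{u,v}Q_{a,\beta}=\lambda\W_{u,v}$.
\end{proposition}
\begin{proof}
Let $(Z_0,G)$ have law $\LL\otimes\sM$. Put $Z_2=GZ_0$ and
\begin{equation}\label{eq:ghat}
\hat\gamma(x)=\Big(1-\frac1m\Big)\frac{Z_0(x)}{\gamma(x)Z_2(x)},\qquad x\in\{0,L\}.
\end{equation}
We shall prove that
\begin{equation}\label{eq:rev0}
\big(Z_0,Z_2,m,\gamma(0),\gamma(L)\big)\overset{d}{=}\big(1/Z_2,1/Z_0,m,\hat\gamma(0),\hat\gamma(L)\big).
\end{equation}
This implies \eqref{eq:rev}, because the substitution in \eqref{eq:rev0} turns the weight
\[
(\gamma(0)/Z_0(0))^{u/\beta}(\gamma(L)/Z_0(L))^{v/\beta}(1-1/m)^{-(u+v)/2\beta}
\]
into the same weight with parameters $(-u,-v)$. The normalizations and the factor $e^{2\psi(\alpha)}$ contribute the constant $\lambda$.

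\emph{Step 1: a reversible measure on triples.} For a triple of paths $(Z_0,Z_1,Z_2)$, put
\[
\kappa=Z_1/Z_2,\qquad\hat\kappa=Z_0/Z_1,\qquad f_1\propto Z_2e^{-\int_0^\cdot\kappa},\qquad g_1\propto Z_1^{-1}e^{-\int_0^\cdot\hat\kappa},
\]
with $f_1(0)=g_1(0)=1$. Equivalently,
\begin{equation}\label{eq:ode}
(g_1Z_1)'=-g_1Z_0,\qquad(Z_2/f_1)'=Z_1/f_1.
\end{equation}
Triples are in bijection with the coordinates $(Z_0,f_1,g_1,\kappa(0),\hat\kappa(L))$. Let $\mathbb T$ be the measure $\LL\otimes\BB^2\otimes\GG^2$ in these coordinates. The reversal $(Z_0,Z_1,Z_2)\mapsto(1/Z_2,1/Z_1,1/Z_0)$ interchanges $\kappa$ and $\hat\kappa$. It replaces $f_1,g_1$ by $\hat f_1\propto g_1Z_1/Z_0$ and $\hat g_1\propto f_1Z_1/Z_2$.

Lemma \ref{lem:Burke}, with $(f,g)=(f_1,Z_1(0)/Z_1)$, says that $(Z_1,f_1,\kappa(0))\mapsto(Z_2,\hat g_1,\kappa(L))$ preserves $\LL\otimes\BB\otimes\GG$. Its mirror image says the same of $(Z_0,g_1,\hat\kappa(L))\mapsto(Z_1,\hat f_1,\hat\kappa(0))$. Hence the reversal preserves $\mathbb T$, and so also $e^{\kappa(L)+\hat\kappa(L)}\mathbb T$.

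\emph{Step 2: relation to $\sM$.} Given $(Z_0,G)$ and $\epsilon\in(0,1/m)$, put $S_+(x)=\int_x^LgZ_0$ and $S_-(x)=\int_0^x\tilde gZ_0$, and form the triple with
\[
Z_1=\frac{S_++\epsilon S_-}{g(1-\epsilon i)},\qquad Z_2=GZ_0=\frac{f(S_-+iS_+)}{\gamma_0}.
\]
Differentiation shows that \eqref{eq:ode} holds with $(f_1,g_1)=(f,g)(1-\epsilon i)/(1-\epsilon)$. So $(1/f_1,1/g_1)$ lies on the orbit used in Lemma \ref{lem:Burke}. Its parameter $s\in(0,s_+)$ is determined by $\epsilon=(s_+-s)/(s_--s)$. With $\theta=\epsilon m/(1-\epsilon m)$, we find
\begin{equation}\label{eq:kappa}
\kappa(0)=\frac{\gamma(0)}{1-\epsilon}=s_--s,\qquad
\kappa(L)=\theta\gamma(L)=\frac\Lambda s-\frac\Lambda{s_+},\qquad
\hat\kappa(L)=\frac{Z_0(L)g_1(L)}{S_-(L)}\cdot\frac{s_--s_+}{s_+-s}.
\end{equation}
Fix $Z_0$, the orbit, $s$ and $s_-$. The first factor in $\hat\kappa(L)$ is then fixed, and $\hat\kappa(L)$ runs over $(0,\infty)$ as $s_+$ runs over $(s,s_-)$. Thus each triple arises from exactly one $(Z_0,G,\epsilon)$. On a fixed orbit $\mathbb T$ equals
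\[
e^{-s_--\Lambda/s-\hat\kappa(L)}\frac{\dd s\,\dd s_+\,\dd s_-}{s(s_+-s)(s_--s_+)}.
\]
For fixed $s_\pm$, the variable $\theta$ is proportional to $(s_+-s)/s$. Comparison with \eqref{eq:Morbit} now gives
\begin{equation}\label{eq:TM}
e^{\kappa(L)+\hat\kappa(L)}\,\mathbb T=\LL\otimes\sM\otimes\frac{\dd\theta}\theta .
\end{equation}

\emph{Step 3: parameters of the reversed triple.} We mark these with hats. The function $1/(\hat f_1\hat g_1)$ is proportional to $Z_0Z_2/(f_1g_1Z_1^2)$, and hence to $Y'$, where $Y=S_-/(S_++\epsilon S_-)$. We have
\[
Y(0)=0,\qquad Y(L)=\frac1\epsilon,\qquad Y'(0)=\frac{\hat\kappa(0)}{1-\epsilon},\qquad Y'(L)=\frac{\hat\kappa(L)}{\epsilon(1-\epsilon m)}.
\]
Therefore $\hat s=\epsilon\hat\kappa(0)/(1-\epsilon)$ and $\hat\Lambda/\hat s=\hat\kappa(L)/(1-\epsilon m)$. Applying \eqref{eq:kappa} to the reversed triple gives $\hat s_-=\hat s/\epsilon$ and $\hat s_+=\hat s/(\epsilon m)$. It follows that
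\[
\hat m=m,\qquad(1-\epsilon)(1-\hat\epsilon)=\frac1{\theta\hat\theta}=1-\frac1m.
\]
By \eqref{eq:kappa} again, the boundary values of $\gamma$ for the reversed triple are those in \eqref{eq:ghat}.

Finally, integrate against \eqref{eq:TM} a function of the left side of \eqref{eq:rev0} times $\chi(\theta)$, where $\chi\geq0$ and $\int\chi(\theta)\dd\theta/\theta=1$, and apply the reversal. Since $\int\chi(\hat\theta)\dd\theta/\theta=1$ as well, we obtain \eqref{eq:rev0}.
\end{proof}

\section{Asymptotics of a single step}\label{sec:step}

In this section $a,\beta\ge a_0$ with $a_0$ large. Constants $c,C$ do not depend on $a$ or $\beta$, and limits are taken as $a,\beta\to\infty$. Put
\[
n=a\min(a,\beta),\qquad\bar q(b)=-\beta^{-1}\psi(b/\beta).
\]
The correlation length of one step will be $1/n$. Since $|\psi^{(j)}(x)|\asymp x^{-j}+x^{-j-1}$ for $j\geq1$, we have for $b=a+O(1)$
\begin{equation}\label{eq:scales}
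|\bar q'(b)|\asymp\frac1n,\qquad\bar q''(b)=\frac\tau2(1+o(1)),\qquad\tau\asymp\frac1{an},\qquad n^{-2}=o(\tau),\qquad1+\alpha=o(n).
\end{equation}

\subsection{The stationary Brownian queue}
We use standard Malliavin calculus \cite{Nua}. Let $\Phi$ be a functional of the increments of a standard Brownian motion $k$ on $[0,1]$. Write $\partial_e$ for the derivative in a Cameron--Martin direction $e$, put $\osc e=\max e-\min e$, and define
\[
|\nabla\Phi|=\sup\{|\partial_e\Phi|:\osc e\le1\},\qquad\|\Phi\|_*^2=\E|\Phi|^2+\E|\nabla\Phi|^2,\qquad\fB=\{\|\Phi\|_*\le1\}.
\]

\begin{lemma}\label{lem:compact}
The set $\fB$ is precompact in $L^2$. Each of its elements is an $L^2$ limit of elements of $2\fB$ that are linear combinations of the functionals $\exp\int\rho\,\dd k$, with $\rho$ a step function.
\end{lemma}
\begin{proof}
Let $\Phi_N$ be the conditional expectation of $\Phi$ given $k(j/N)$, $j\le N$. Linear interpolation does not increase oscillation, so $\|\Phi_N\|_*\le\|\Phi\|_*$. If $e$ vanishes on the grid, then $\osc e\le N^{-1/2}\|e'\|_2$. The Gaussian Poincar\'e inequality therefore gives $\|\Phi-\Phi_N\|_2\le CN^{-1/2}\|\Phi\|_*$. On functions of the grid values, $\|\cdot\|_*$ is equivalent to the Gaussian Sobolev norm on $\R^N$. That Sobolev space embeds compactly in $L^2$, and exponentials span a dense subspace of it.
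\end{proof}

Let $k$ and $B$ be independent two-sided standard Brownian motions, let $X=B-k$, and define
\begin{equation}\label{eq:q}
q(x)=\frac1\beta\log\Big(\beta^2\int_{-\infty}^xe^{\beta(X(x)-X(y)-b(x-y))}\,\dd y\Big).
\end{equation}
By Dufresne's identity \cite{Duf}, $e^{-\beta q(x)}$ has the Gamma$(b/\beta)$ law. So for $b\asymp a$, the variable $q(x)$ has mean $\bar q(b)$ and variance $O(1/n)$, and each exponential moment of $|q(x)-\bar q(b)|$ stays bounded.

For $z<x$, let $\fp(x,z)$ be the fraction of the integral \eqref{eq:q} that comes from $y<z$. Put $M=\sup_{t\ge0}(|X(x)-X(x-t)|-bt/2)$. Bounding the integrand from above and below gives
\begin{equation}\label{eq:M}
\fp(x,x-t)\le3e^{\beta(2M-bt/2)},\qquad\PP(M>y)\le2e^{-by/4}.
\end{equation}
We distinguish whether $M>bt/8$ and use $\fp\le1$. For $b\asymp a$ this yields
\begin{equation}\label{eq:tail}
\|\fp(x,x-t)\|_p\le Ce^{-cnt/p},\qquad p\ge1.
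\end{equation}
These bounds remain true if a bounded drift is added to $X$.

\begin{lemma}\label{lem:queue}
Let $b=a+O(1)$ and $\varphi\in C^1[0,1]$.
\begin{itemize}
\item[(i)] We have $\|\ip\varphi{q-\bar q(b)}\|_p\le C_p/n$, and $|\E[\Phi\cdot(q(x)-\bar q(b))]|\le C/n$ for $\Phi\in\fB$.
\item[(ii)] There is a linear functional $\ell_\varphi$, bounded and uniformly $L^2$-continuous on $\fB$, such that uniformly over $\Phi\in\fB$,
\begin{equation}\label{eq:queue}
\E\big[\Phi\ip\varphi{q-\bar q(b)}\big]=\bar q'(b)\,\E\Big[\Phi\int_0^1\varphi\,\dd k\Big]+\tau\ell_\varphi(\Phi)+o(\tau).
\end{equation}
If $\Phi=\exp\int\rho\,\dd k$ with $\rho$ of bounded variation, then $\ell_\varphi(\Phi)=\frac14\E[\Phi]\int\varphi\rho^2$.
\end{itemize}
\end{lemma}
\begin{proof}
The Malliavin derivative of $q(x)$ with respect to $X$ at $z<x$ is
\[
\fp(x,z)=\frac1{1+e^{-\beta q(z)}A_{z,x}},\qquad A_{z,x}=\beta^2\int_z^xe^{\beta(X(z)-X(y)+b(y-z))}\,\dd y.
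\]
The variable $A_{z,x}$ is independent of the past $\mathcal F_z$. By the Clark--Ocone formula, $q(x)-\bar q(b)=\int_{-\infty}^x\E[\fp(x,z)\,|\,\mathcal F_z]\,\dd X(z)$, and so
\[
\ip\varphi{q-\bar q(b)}=\int_{-\infty}^1\sigma(z,q(z))\,\dd X(z),\qquad
\sigma(z,y)=\int_{z\vee0}^1\varphi(x)\,\E\frac1{1+e^{-\beta y}A_{z,x}}\,\dd x.
\]
The first bound in (i) follows from \eqref{eq:tail} and the Burkholder inequality. For any adapted integrand $\sigma$, Gaussian integration by parts gives
\begin{equation}\label{eq:ibp}
\E\Big[\Phi\int\sigma\,\dd X\Big]=-\E[\partial_U\Phi],\qquad U(x)=\int_0^x\sigma.
\end{equation}
Since $\osc U\le\int|\sigma|$, this and \eqref{eq:tail} give the second bound in (i).

For (ii), apply \eqref{eq:ibp} to $\sigma(z,q(z))$ and write $U=\E U+\tau V$. Differentiating \eqref{eq:q} in $b$ shows that $\int_0^\infty\E\fp(x,x-t)\,\dd t=-\bar q'(b)$. By \eqref{eq:tail} and stationarity, $\E U(x)=-\bar q'(b)\int_0^x\varphi+O(n^{-2})$ uniformly in $x$. This produces the first term in \eqref{eq:queue}. It remains to show that $\ell(\Phi)=-\E[\partial_V\Phi]$ converges uniformly on $\fB$.

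\emph{Equicontinuity.} We claim that
\begin{equation}\label{eq:stein}
|\partial_y\sigma(z,y)|\le\|\varphi\|_\infty/b.
\end{equation}
The $y$-derivative of $(1+e^{-\beta y}A)^{-1}$ is $w(\beta^{-1}\log A-y)$, where $w(x)=\beta e^{\beta x}/(1+e^{\beta x})^2$ is a probability density. By time reversal, $\beta^{-1}\log A_{z,z+t}$ has for each $t$ the law of
\[
Y_t=\beta^{-1}\log\Big(\beta^2\int_0^te^{\beta(X(t)-X(s)+b(t-s))}\,\dd s\Big).
\]
This is a diffusion with martingale part $X$ and drift at least $b$. Let $W(-\infty)=0$ and $W'(x)=\int_{-\infty}^xe^{-b(x-s)}w(s)\,\dd s$. Then $W''+bW'=w$, $W'\ge0$ and $0\le W\le1/b$. It\^o's formula for $W(Y_t-y)$ gives $\E\int_0^\infty w(Y_t-y)\,\dd t\le1/b$, which proves \eqref{eq:stein}.

By \eqref{eq:stein} and \eqref{eq:scales}, the Malliavin derivative of $V(x')-V(x)$ at $s$ is bounded in modulus by $Cn\int_x^{x'}\fp(z,s)\mathbf 1_{s<z}\,\dd z$. The Clark--Ocone formula, the Burkholder inequality and Young's inequality then give
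\[
\|V(x')-V(x)\|_4^2\le C\int_\R\Big(n\int_x^{x'}e^{-cn|z-s|}\,\dd z\Big)^2\dd s\le C|x'-x|.
\]
By Kolmogorov's criterion the $C^{1/5}$ norm of $V$ is bounded in $L^4$. Let $V_N=\sum_{j=1}^NV(j/N)e_j$ be the linear interpolation of $V$, where the $e_j$ are hat functions. Then $\osc(V-V_N)$ has $L^2$ norm at most $CN^{-1/5}$. The same derivative bound gives $\|\partial_{e_j}V(x)\|_2\le CN$, and
\[
\E[V(j/N)\,\partial_{e_j}\Phi]=\E\Big[\Phi\Big(V(j/N)\int e_j'\,\dd k-\partial_{e_j}V(j/N)\Big)\Big].
\]
Consequently, for every $N$ and uniformly in $a$ and $\beta$,
\begin{equation}\label{eq:equi}
|\ell(\Phi)|\le CN^{-1/5}\|\Phi\|_*+C_N\|\Phi\|_2.
\end{equation}

\emph{Exponentials.} Let $\Phi=\exp(\int\rho\,\dd k-\frac12\int\rho^2)$, where $\rho$ is a step function vanishing outside $[0,1]$. Weighting by $\Phi$ replaces $b(x-y)$ in \eqref{eq:q} by $\int_y^x(b+\rho)$. Let $d(x)$ be the distance from $x$ to the jumps of $\rho$. Interpolate linearly between $\rho$ and the constant $\rho(x)$. The derivative of $q(x)$ along this interpolation is at most $C\int_{d(x)}^\infty\fp(x,x-t)\,\dd t$ in modulus. Hence \eqref{eq:tail} gives
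\[
|\E[\Phi q(x)]-\bar q(b+\rho(x))|\le Cn^{-1}e^{-cnd(x)}.
\]
The right side has integral $O(n^{-2})$. Taylor's formula and \eqref{eq:scales} now show that $\ell(\Phi)\to\frac14\int\varphi\rho^2$.

By \eqref{eq:equi} the functionals $\ell$ are uniformly $L^2$-equicontinuous on $2\fB$. Lemma \ref{lem:compact} therefore gives uniform convergence on $\fB$. The formula for $\rho$ of bounded variation follows by approximation.
\end{proof}

\subsection{Decoupling of the two boundaries}
Let $\sP^u$ be the law of the kernel \eqref{eq:G} on $[0,\infty)^2$ when $\log f$ and $\log g$ are standard Brownian motions with drift $-\alpha$, the variable $\gamma_0$ is Gamma$(\alpha+u/\beta)$, and all three are independent. Let $\bar\sP^v$ be the reflection of $\sP^v$.

\begin{lemma}\label{lem:dec}
The measure \eqref{eq:law} is well defined, and
\begin{equation}\label{eq:holder}
\sM^{u,v}_{a,\beta}[\xi_0]\le e^{C(1+\alpha)}\,\sP^u[\xi_0^3]^{1/3}\qquad\text{for every random variable }\xi_0\ge0.
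\end{equation}
Let $1/8\le x\le3/4$. If $\xi_0$ and $\xi_1$ depend only on the restrictions of $G$ to $[0,xL]^2$ and to $[(x+\frac18)L,L]^2$ respectively, then
\begin{equation}\label{eq:dec}
\big|\sM^{u,v}_{a,\beta}[\xi_0\xi_1]-\sP^u[\xi_0]\,\bar\sP^v[\xi_1]\big|\le Ce^{-cn}\|\xi_0\|_{L^{12}(\sP^u)}\|\xi_1\|_{L^{12}(\bar\sP^v)}.
\end{equation}
\end{lemma}
\begin{proof}
With $W=\frac12\log(f/g)$ we have
\[
G(x,y)=e^{W(x)-W(y)}\big(\gamma(x)\gamma(y)\big)^{-1/2}\exp\Big(-\tfrac12\Big|\int_x^y\gamma\Big|\Big).
\]
Under $\sP^u$, the process $W$ is a Brownian motion independent of $\gamma$, and $\dd\log\gamma=\sqrt2\,\dd B+(2\alpha-\gamma)\,\dd x$. This diffusion is reversible with respect to the Gamma$(2\alpha)$ law. Let $\pi$ denote the stationary version, and let
\[
w_u(\gamma)=\frac{\Gamma(2\alpha)}{\Gamma(\alpha+u/\beta)}\,\gamma^{u/\beta-\alpha},
\]
so that $\sP^u=w_u(\gamma(0))\pi$ and $\bar\sP^v=w_v(\gamma(L))\pi$. We use the Cameron--Martin theorem and the identity $1/(fg)(L)=m\gamma(L)/\gamma(0)$. They show that, up to a factor $1+O(e^{-cn})$, the measure \eqref{eq:law} is proportional to $\mathbf 1_\cH\mathsf R$, where
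\[
\mathsf R=w_u(\gamma(0))\,w_v(\gamma(L))\,\pi,\qquad\cH=\Big\{\int_0^L\gamma\ge\frac{\alpha L}{20}\Big\}.
\]

Write $\Theta$ for any quantity bounded by $e^{C(1+\alpha)}$. By \eqref{eq:scales}, such factors are absorbed by $e^{-cn}$. For $a\ge6\max(|u|,|v|)$, Stirling's formula gives $\pi[w_u^{3/2}]+\pi[w_v^{3/2}]\le\Theta$ and $\pi(\gamma\le\alpha/20)\ge1/\Theta$. The semigroup of $\gamma$ preserves decreasing functions and their $\pi$-means. So the image of a decreasing $w\geq0$ is at most $\Theta\pi[w]$ on $[\alpha/20,\infty)$. By the strong Markov property, from any starting point,
\begin{equation}\label{eq:hit}
\E\Big[w(\gamma(t));\ \max_{[0,t]}\gamma\ge\alpha/20\Big]\le\Theta\,\pi[w].
\end{equation}
Taking $w=w_v^{3/2}$ and using H\"older's inequality, we get for $\xi_0\geq 0$
\begin{equation}\label{eq:holder2}
\mathsf R[\xi_0\mathbf 1_\cH]\le\Theta\,\sP^u[\xi_0^3]^{1/3},\qquad\sP^u[\xi_0]\le\Theta\,\pi[\xi_0^3]^{1/3}.
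\end{equation}

Let $\cH_0=\{\int_0^{L/8}\gamma\ge\alpha L/20\}\subset\cH$, and let $\cH_1$ be its reflection. Under $\pi$, the process $\gamma(Lx)$ is $e^{-\beta q(x)}$ with $b=2a$, and $\exp(-\int_0^{L/8}\gamma)=\fp(1/8,0)$. By \eqref{eq:M},
\[
\pi(\cH_1^c)=\pi(\cH_0^c)\le\PP(M>a/40)\le Ce^{-cn}.
\]
By \eqref{eq:holder2} and reflection, the same bound holds under $\mathbf 1_\cH\mathsf R$, $\sP^u$ and $\bar\sP^v$.

Suppose first that $|\xi_0|,|\xi_1|\le1$. By reversibility and \eqref{eq:hit}, the conditional $\pi$-expectation of $w_u(\gamma(0))\xi_0\mathbf 1_{\cH_0}$ given $\gamma(xL)$ is bounded by $\Theta$. The same holds on the right. The stationary law of $\log\gamma$ is log-concave with variance $\psi'(2\alpha)\le CL/n$. A log-concave law on $\R$ has Poincar\'e constant at most $12$ times its variance \cite{Bob}, so the spectral gap of $\gamma$ is at least $cn/L$. The Markov property across the gap of length $L/8$ gives
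\[
\big|\mathsf R[\xi_0\xi_1\mathbf 1_{\cH_0\cap\cH_1}]-\sP^u[\xi_0\mathbf 1_{\cH_0}]\,\bar\sP^v[\xi_1\mathbf 1_{\cH_1}]\big|\le\Theta e^{-cn}.
\]
In particular $\mathsf R(\cH)=1+O(e^{-cn})$. This proves \eqref{eq:holder}, and also \eqref{eq:dec} with supremum norms on the right. For variables of $L^{12}$ norm one, truncate at $e^{cn/4}$ and bound the remainder by \eqref{eq:holder} and its reflection.
\end{proof}

\subsection{Verification of the assumption}
For a fixed $R$, let $\mathfrak K$ be the class of shift-invariant locally Lipschitz functionals with $|\Phi|+|\nabla\Phi|\le Re^{R\osc k}$.

\begin{proposition}\label{prop:step}
Let $k$ be a standard Brownian motion independent of $\cT$, let $\Delta=\cT k-k$, and let $\varphi\in C^1[0,1]$.
\begin{itemize}
\item[(i)] We have $\|\ip\varphi\Delta\|_8=O(1/n)$, and each exponential moment of $|\ip\varphi\Delta|$ stays bounded.
\item[(ii)] The quantity $\tau^{-1}\E[\Phi(k)\ip\varphi\Delta]$ converges uniformly over $\Phi\in\mathfrak K$. The limit is bounded and $L^2$-continuous on $\mathfrak K$. For $\Phi=\exp\int\rho\,\dd k$ with $\rho\in C^1$, it equals $\frac12\E[\Phi]\int\varphi\rho^2$.
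\end{itemize}
\end{proposition}
\begin{proof}
By a partition of unity and reflection, we may assume that $\varphi$ is supported in $[0,2/3]$. By the Cameron--Martin theorem we may give $k$ the drift $u$, provided that we enlarge $R$ and prove (i) with $16$ in place of $8$. Extend $k$ to $[0,\infty)$, and extend $f$ and $g$ beyond $L$ as under $\sP^u$.

\emph{Reduction to the half-line.} Define $\Delta^\circ$ and $\Delta^\infty$ like $\Delta$, with the integral in \eqref{eq:T} taken over $[0,3L/4]$ and over $[0,\infty)$ respectively. Let $Z_0(y)=e^{\beta k(y/L)}$. By \eqref{eq:G}, on $[0,2/3]$ we have
\[
\Delta^\circ\le\Delta\le\Delta^\infty\le\Delta^\circ+\mathcal E,\qquad
\mathcal E=\frac1\beta\log\bigg(1+\frac{\int_{3L/4}^\infty gZ_0}{\int_{2L/3}^{3L/4}gZ_0}\bigg).
\]
As in \eqref{eq:M}, $\mathcal E\le\beta^{-1}\log(1+6e^{\beta(2M-ca)})$, where $\sP^u(M>y)\le2e^{-cay}$. Thus $\mathcal E\le2M+2$ always, and $\mathcal E\le Ce^{-cn}$ outside an event of $\sP^u$-probability $Ce^{-cn}$.

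Now \eqref{eq:holder} lets us replace $\Delta$ by $\Delta^\circ$, and \eqref{eq:dec} lets us replace the law of $G$ by $\sP^u$. We can then replace $\Delta^\circ$ by $\Delta^\infty$. The moments needed for these steps are bounded below, and each step costs $O(e^{-cn})$. So it suffices to prove the proposition for $\Delta^\infty$ under $\sP^u$.

\emph{Two queues.} By Fubini's theorem, $\int_0^\infty G(\cdot,y)Z_0(y)\,\dd y=Z_2$, where
\[
Z_1(x)=\frac1{g(x)}\int_x^\infty gZ_0,\qquad Z_2(x)=f(x)\Big(\frac{Z_1(0)}{\gamma_0}+\int_0^x\frac{Z_1}f\Big).
\]
Put $k_j=\beta^{-1}\log Z_j(L\,\cdot)$, $q_1=k_1-k$ and $q_2=k_2-k_1$. Then $\Delta^\infty=q_1+q_2-2\bar q(a)$. The process $q_1$ is the mirror image of \eqref{eq:q} with $b=a-u$, driven by $\tilde k(x)=k(x)-ux$.

The Burke theorem of \cite[Theorem 5]{OY} states that $k_1-k_1(0)$ is a Brownian motion with drift $u$. It also states that this process is independent of the pair formed by $q_1(0)$ and the normalized path $\hat f\propto gZ_1/Z_0$. Since $\gamma_0$ is independent and has the stationary law, $q_2$ is a copy of \eqref{eq:q} with $b=a+u$, driven by $\tilde k_1(x)=k_1(x)-ux$. Part (i) follows from Lemma \ref{lem:queue}(i), Jensen's inequality and \eqref{eq:scales}.

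To treat $q_2$ in (ii), let $\tilde\Phi(k_1)$ be the conditional expectation of $\Phi(k)$ given the increments of $k_1$. We have
\[
\frac1{Z_0(x)}=\hat f(x)\Big(\frac{e^{\beta q_1(0)}}{Z_1(0)}+\int_0^x\frac1{\hat fZ_1}\Big).
\]
So $k$ is obtained from $k_1$ by an independent order-preserving map that commutes with shifts. Such a map does not increase the oscillation of a difference, and therefore $\|\tilde\Phi\|_*\le\|\Phi\|_*$. Moreover
\[
\|\tilde\Phi-\Phi\|_2\le\|\Phi(k)-\Phi(k_1)\|_2\to0\qquad\text{uniformly on }\mathfrak K.
\]
Indeed, this holds for bounded continuous cylinder functions because $q_1(x)-q_1(0)\to0$ in probability. It extends to $L^2$-precompact sets because the increments of $k$ and $k_1$ have the same law. Hence $\ell_\varphi(\tilde\Phi)=\ell_\varphi(\Phi)+o(1)$ uniformly.

Apply \eqref{eq:queue} to $q_2$ and $\tilde\Phi$, and its mirror image to $q_1$ and $\Phi$. This gives
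\begin{align*}
\E[\Phi\ip\varphi{\Delta^\infty}]={}&\big(\bar q(a+u)+\bar q(a-u)-2\bar q(a)\big)\E[\Phi]\int\varphi+2\tau\ell_\varphi(\Phi)+o(\tau)\\
&+\big(\bar q'(a+u)-\bar q'(a-u)\big)\E\Big[\Phi\int\varphi\,\dd\tilde k\Big]+\bar q'(a+u)\,\E\Big[\Phi\int\varphi\,\dd q_1\Big].
\end{align*}
After an integration by parts in $x$, the last term is $O(n^{-2})$ by Lemma \ref{lem:queue}(i). By \eqref{eq:scales}, the limit in (ii) is therefore
\[
\frac{u^2}2\E[\Phi]\int\varphi+u\,\E\Big[\Phi\int\varphi\,\dd\tilde k\Big]+2\ell_\varphi(\Phi).
\]
If weighting by $\Phi$ gives $k$ the drift $\rho$, then $\tilde k$ has drift $\rho-u$, and the three terms add up to $\frac12\E[\Phi]\int\varphi\rho^2$.
\end{proof}

\begin{proposition}\label{prop:verify}
The kernels defined by \eqref{eq:T} satisfy Assumption \ref{as}, and
\begin{equation}\label{eq:lambda}
\lambda_{a,\beta}=1+\tfrac16(u^3+v^3)\tau+o(\tau).
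\end{equation}
\end{proposition}
\begin{proof}
Condition (i) is Proposition \ref{prop:comm}.

Let $F\in\fA_\eta$ and $\varphi=u+v+\ii\eta$. Apply \eqref{eq:rev} to $\Psi(h,h')=F(h')e^{\ip\varphi h}\mathbf 1_{[0,1]}(h(0))$ and integrate out the Lebesgue variable on both sides. We obtain
\begin{equation}\label{eq:muQ}
\mu_\eta(QF)=\lambda\,\E\big[\Phi(k)e^{-\ip\varphi\Delta}\big],\qquad\mu_\eta(F)=\E[\Phi(k)],
\end{equation}
where $\Delta=\hat\cT k-k$ and
\[
\Phi(k)=F(-k)\,e^{-\ip\varphi k+uk(0)+vk(1)}.
\]
If $\|F\|_{\rm BL}\le1$, then $\Phi$ lies in a fixed class $\mathfrak K$. This remains so when $\eta$ is replaced by $\theta\eta$ with $|\theta|\le1$. By Proposition \ref{prop:step}(i), for the parameters $(-u,-v)$,
\[
\E\big[\Phi e^{-\ip\varphi\Delta}\big]=\E[\Phi]-\E[\Phi\ip\varphi\Delta]+O(n^{-2}).
\]
First take $F=1$ and $\eta=0$. Then $\Phi=\exp\int\rho\,\dd k$ with $\rho(x)=(u+v)x-u$, and $\frac12(u+v)\int\rho^2=\frac16(u^3+v^3)$. Since $Q1=1$, Proposition \ref{prop:step}(ii) gives \eqref{eq:lambda}. Condition (ii) follows after enlarging $a_0$. For general $F$, the same proposition and \eqref{eq:muQ} give condition (iii).

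For (iv), fix $a$ and let $\beta\to\infty$, so that $\tau\to4/a^3$. Under $\sP^u$, the processes $B_1=\beta^{-1}\log f(L\,\cdot)$ and $B_2=\beta^{-1}\log g(L\,\cdot)$ are standard Brownian motions with drift $-a$. We may assume that $-\beta^{-1}\log\gamma_0$ converges almost surely to an independent exponential variable $\mathsf e$ of rate $a+u$. By Laplace's method, $\cT h$ converges uniformly to
\begin{equation}\label{eq:LPP}
\max_{0\le y\le1}\big[B_1(x)+B_2(y)+\Sigma(x\wedge y)+h(y)\big]-\frac2a,\qquad\Sigma(x)=\mathsf e\vee\max_{[0,x]}(-B_1-B_2).
\end{equation}
The weight $w_v(\gamma(L))\mathbf 1_\cH$ converges almost surely to a constant multiple of
\begin{equation}\label{eq:LPPw}
e^{(a-v)(B_1+B_2+\Sigma)(1)}\,\mathbf 1_{\{\Sigma(1)-\mathsf e\ge a/20\}}.
\end{equation}
By \eqref{eq:hit} it is bounded in $L^{3/2}(\sP^u)$, hence uniformly integrable. So $Q_{a,\beta}\to Q_{a,\infty}$, the kernel of the last passage step \eqref{eq:LPP} under the weight \eqref{eq:LPPw}.
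\end{proof}

\section{The open KPZ equation and the KPZ fixed point}\label{sec:KPZ}

\subsection{The weak noise limit}
Let $P_t^\beta$ be the transition semigroup of the process \eqref{eq:H}, where $L=\beta^2$. The next result is an intermediate disorder limit in the spirit of \cite{AKQ}.

\begin{proposition}\label{prop:SHE}
Fix a sufficiently large $\beta$. If $a\to\infty$ and $l\tau_{a,\beta}\to t$, then $Q_{a,\beta}^l\to P_t^\beta$.
\end{proposition}
\begin{proof}
Here constants may depend on $\beta$ and $t$, and $n=\alpha L$. Put $\bar\alpha=\alpha-\frac12$ and $\delta=\beta^3\tau$. Then
\[
\delta\sim2/\bar\alpha^2,\qquad e^{2\psi(\alpha)}=\bar\alpha^2e^{\delta/24+o(\delta)}.
\]
The last factor accounts for the centring in \eqref{eq:H}. Let $Z_l=\bar\alpha^2G_lZ_{l-1}$, with independent kernels $G_l$ of law \eqref{eq:law} and a positive continuous $Z_0$. We first show that $Z_l$ converges in law in $L^2[0,L]$ to the solution of \eqref{eq:SHE} at time $\beta^3t$.

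\emph{Moments of one step.} Let $\sK=\bar\alpha^2(\bar\alpha^2-\partial^2)^{-1}$, with the boundary conditions in \eqref{eq:SHE}, and put $\sN=\bar\alpha^2G-\sK$. We claim that
\begin{gather}
|\E\sN(x,y)|\le Ce^{-c\alpha},\qquad\|\sN(x,y)\|_6\le C\alpha^{1/2}e^{-c\alpha|x-y|},\label{eq:N1}\\
|\E[\sN(x,y)\sN(x',y')]|\le C\alpha\,e^{-c\alpha\operatorname{diam}\{x,y,x',y'\}},\label{eq:N2}\\
\delta^{-1}\iiint\E[\sN(x,y)\sN(x',y')]\,\dd y\,\dd x'\,\dd y'\to1,\qquad0<x<L.\label{eq:N3}
\end{gather}
Consider first the law $\sP^u$, and write
\[
G(x,y)=\frac{f(x)g(y)}{\gamma_0}+\int_0^{x\wedge y}\frac{f(x)g(y)}{f(z)g(z)}\,\dd z.
\]
With $d=x+y-2z$, the integrand is $e^{-\bar\alpha d}$ times a lognormal variable of mean one. Hence
\[
\sP^u[G(x,y)]=\frac{e^{-\bar\alpha|x-y|}}{2\bar\alpha}+\Big(\frac1{\bar\alpha+u/\beta-1/2}-\frac1{2\bar\alpha}\Big)e^{-\bar\alpha(x+y)}.
\]
This is the resolvent kernel on the half-line with the left boundary condition of \eqref{eq:SHE}. On $[0,3L/4]^2$ it differs from $\sK/\bar\alpha^2$ by $O(e^{-c\alpha})$.

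The lognormal variable differs from $1$ by at most $C_p\sqrt d\,e^{C_pd}$ in $L^p$, and $1/\gamma_0$ has relative fluctuations of order $\alpha^{-1/2}$. Two terms are independent if their intervals $[z,x\vee y]$ are disjoint, with $z=0$ for the boundary term. Integration in $z$ gives the analogues of \eqref{eq:N1} and \eqref{eq:N2} under $\sP^u$. The covariance of two of the lognormal variables is
\[
\exp\big(|[z,x]\cap[z',x']|+|[z,y]\cap[z',y']|\big)-1.
\]
The overlap of two intervals of lengths $s$ and $s'$, integrated over their relative position, equals $ss'$. In \eqref{eq:N3} the four lengths carry independent exponential weights of rate $\bar\alpha$. So the integral is asymptotic to $2/\bar\alpha^2$, as required.

We pass to the law \eqref{eq:law} by Lemma \ref{lem:dec}. If $|x-y|\ge L/100$, then \eqref{eq:holder} gives $\|\sN(x,y)\|_6\le Ce^{-c\alpha}$, because $L$ is large. For two pairs closer than this there are three cases. Both lie in $[0,3L/4]$, or both lie in $[L/4,L]$, or one lies in $[0,3L/8]$ and the other in $[L/2,L]$. In each case \eqref{eq:dec} or its reflection reduces the moments to half-line moments, with error $O(e^{-c\alpha})$. This proves \eqref{eq:N1}--\eqref{eq:N3}.

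\emph{Reduction to finitely many modes.} Let $e_j$ be the orthonormal eigenfunctions of $-\partial^2$, with eigenvalues $\omega_j\sim(\pi j/L)^2$. They are uniformly bounded, and $\sK e_j=\varkappa_je_j$ with $\varkappa_j=(1+\omega_j/\bar\alpha^2)^{-1}$. Norms and inner products are now those of $L^2[0,L]$. By \eqref{eq:N2} and the Schur test,
\[
\E\ip{e_j}{\sN Z}^2\le C\delta\|Z\|^2,\qquad\E\|\sN Z\|^2\le C\delta^{1/2}\|Z\|^2.
\]
For $1\le i\le l$ we have $\sum_j\varkappa_j^{2i}\le C(i\delta)^{-1/2}$. Hence, for $0\le i\le l$,
\begin{equation}\label{eq:KN}
\E\|\sK^i\sN Z\|^2\le C\delta\,((i+1)\delta)^{-1/2}\|Z\|^2.
\end{equation}
Replace $\sN$ by $\sN-\E\sN$ for the moment. Then the terms in
\[
Z_l=\sK^lZ_0+\sum_{i=1}^l\sK^{l-i}\sN_iZ_{i-1}
\]
are orthogonal. By \eqref{eq:KN} and the singular Gronwall inequality, $\E\|Z_l\|^2\le C\|Z_0\|^2$. Given this bound, Duhamel's formula shows that restoring $\E\sN=O(e^{-c\alpha})$ in each of the $O(\alpha^2)$ steps has a negligible effect.

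Let $\Pi$ be the projection on $e_1,\dots,e_N$. Define $Z^N_0=\Pi Z_0$ and $Z_l^N=\Pi(\sK+\sN_l)Z^N_{l-1}$. For large $j$ we have $\delta\sum_{i\ge1}\varkappa_j^{2i}\le C/\omega_j$. The same Gronwall argument therefore gives
\[
\E\|Z_l-Z_l^N\|^2\le C\big(\|Z_0-\Pi Z_0\|^2+(N^{-1}+\delta^{1/2})\|Z_0\|^2\big).
\]
The mild solution of \eqref{eq:SHE} and its Galerkin approximation satisfy this estimate with $\delta=0$, by It\^o's isometry and the same proof.

For fixed $N$, the chain $Z_l^N$ is driven by independent $N\times N$ matrices with mean $1-\frac\delta2\operatorname{diag}(\omega_j)+o(\delta)$. By \eqref{eq:N2} and \eqref{eq:N3}, their entries have covariances $\delta\int e_ie_je_{i'}e_{j'}+o(\delta)$. By \eqref{eq:N1}, their centred sixth moments are $O(\alpha^{-3})=o(\delta)$. The diffusion approximation theorem \cite[Corollary 7.4.2]{EK} shows that the chain converges to the Galerkin approximation of \eqref{eq:SHE}. This proves convergence in law in $L^2[0,L]$.

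Finally, apply Lemma \ref{lem:tight} with $\mathsf m(h)=(2\beta)^{-1}\log\int_0^1e^{2\beta h}$. This functional is tight because the limit $Z$ is positive. The map $h\mapsto e^{\beta h}$ from $\cC$ to $L^2$ is continuous and injective, so it identifies the limit in $\cC$.
\end{proof}

\subsection{The main result}

\begin{theorem}\label{thm:main}
For all $u,v\in\R$ there is a semigroup $(P_t^{u,v})_{t\ge0}$ of admissible kernels on $C[0,1]$, continuous in $t$, whose Markov process $\fH$ has the following properties.
\begin{itemize}
\item[(i)] If $H_0^L\to h$ uniformly, then for all $t_1,\dots,t_d\ge0$, as $L\to\infty$,
\[
(H^L_{t_1},\dots,H^L_{t_d})\Longrightarrow(\fH_{t_1},\dots,\fH_{t_d})\quad\text{in }C[0,1]^d,\qquad\text{where }\fH_0=h.
\]
\item[(ii)] We have $Q^l_{a,\beta}\to P_t^{u,v}$ whenever $a,\beta\to\infty$ and $l\tau_{a,\beta}\to t$. For the last passage model \eqref{eq:LPP}--\eqref{eq:LPPw}, we have $Q_{a,\infty}^{\lfloor a^3t/4\rfloor}\to P_t^{u,v}$ as $a\to\infty$.
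\item[(iii)] If $\fH_0$ has law $\Pi_{u,v}$, then so does $\fH_t-\fH_t(0)$ for every $t\ge0$.
\item[(iv)] For Borel functions $F_0,F_1\ge0$, with $\check F_0(h)=F_0(-h)$,
\[
\int F_0(h)\,P_t^{u,v}F_1(h)\,\W_{u,v}(\dd h)=e^{t(u^3+v^3)/6}\int F_1(h)\,(P_t^{-u,-v}\check F_0)(-h)\,\W_{u,v}(\dd h).
\]
\end{itemize}
\end{theorem}
\begin{proof}
Theorem \ref{thm:frame} and Proposition \ref{prop:verify} give the semigroup and the joint limit in (ii). The limit in $\beta$ for fixed $a$ exists by Assumption \ref{as}(iv). The limit in $a$ for fixed $\beta$ exists by Proposition \ref{prop:SHE}. Both iterated limits therefore equal the joint one. The first gives the rest of (ii). The second gives $P_t^\beta\to P_t^{u,v}$, and (i) follows because these kernels are admissible.

For (iii) we use the stationary law of the open KPZ equation. It was established for all real parameters in \cite[Theorem 1.1]{DGR}; see also \cite{SY}. In the variables \eqref{eq:H}, it is the law of $B_1$ under the density proportional to
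\[
\Big(\int_0^1e^{-\beta X}\Big)^{-(u+v)/\beta}e^{-vX(1)},\qquad X=B_1-B_2.
\]
This expression is bounded by $e^{C\|X\|_\infty}$ and converges to \eqref{eq:stat}. So the stationary laws converge to $\Pi_{u,v}$ in total variation, and (iii) follows from (i).

Iterating \eqref{eq:rev} gives the identity in (iv) for $Q^l_{a,\beta}$, with the factor $\lambda^l$. For Lipschitz $F_0,F_1$ of bounded support, we pass to the limit using (ii) and \eqref{eq:lambda}. The general case follows by a monotone class argument.
\end{proof}

\begin{remark}
Taking $F_0=1$ in (iv) gives $\W_{u,v}P_t^{u,v}=e^{t(u^3+v^3)/6}\W_{u,v}$. In particular, if $\fH_0$ is a standard Brownian motion with drift $-v$, then at every time
\[
\E\big[e^{(u+v)\fH_t(0)}\big]=e^{t(u^3+v^3)/6}.
\]
\end{remark}

\begin{remark}
The proof also identifies the generator on Brownian initial data. Let $\mathcal A_\eta(F)$ be the limit in Assumption \ref{as}(iii). By Proposition \ref{prop:step}(ii), it is continuous under pointwise convergence on bounded subsets of $\fA_\eta$. Summing over the steps gives
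\[
\mu_\eta(P_tF)-\mu_\eta(F)=\int_0^t\mathcal A_\eta(P_sF)\,\dd s.
\]
Take $F(h)=e^{\ii\ip{\eta_1}h}$, where $\eta_1\in C^1$ and $\int(\eta+\eta_1)=0$, and put $\rho(x)=u-\int_0^x(u+v+\ii\eta+\ii\eta_1)$. The formula for exponentials in Proposition \ref{prop:step} extends analytically to complex $\rho$, and yields
\[
\frac{\dd}{\dd t}\Big|_{t=0}\mu_\eta(P_tF)=\frac\ii2\,\mu_\eta(F)\int_0^1\eta_1\rho^2.
\]
This is a weak form of the equation $\partial_t\fH=\frac12(\partial_x\fH)^2$, with the square Wick ordered and with boundary slopes $\rho(0)=u$ and $\rho(1)=-v$. Taking $\int\eta_1=0$ shows that the shape of $\fH_t$ does evolve, so the limit is not a mere vertical motion.
\end{remark}

\end{document}
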